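\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\E}{\mathscr E_p}
\newcommand{\W}{\mathscr W}
\newcommand{\Q}{\mathcal Q}
\newcommand{\U}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\ba}{\mathbf a}
\newcommand{\bD}{\mathbf D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[$p$-Harmonic Diffeomorphisms]{$p$-Harmonic Diffeomorphisms\\ between Riemannian surfaces}
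\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Jost and Schoen (1982) states that every diffeomorphism between closed Riemannian surfaces is homotopic to a harmonic diffeomorphism of least energy. We prove the same for the $p$-harmonic energy, for all $2<p<\infty$ and arbitrary smooth metrics. For $p<2$ the statement is false. In fact, every minimizer among monotone Sobolev mappings is a $\mathscr C^\infty$-diffeomorphism; for surfaces with boundary this holds over the interior of the target. The proof rests on replacement in pre-cells and on an interior Harnack inequality for the Jacobian. As applications, we extend the theorems of Schoen--Yau and Sampson, of Lewy, and of Rad\'o--Kneser--Choquet to the coupled $p$-harmonic system.
\end{abstract}

\maketitle

\section{Introduction}

Is a deformation of least energy invertible? The question is common to Geometric Function Theory and Nonlinear Elasticity. For the Dirichlet energy of mappings between closed surfaces it was answered four decades ago. Here we answer it for the $p$-harmonic energy.

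Let $\sX$ and $\sY$ be closed, connected, oriented surfaces of the same genus, with $\mathscr C^\infty$-smooth Riemannian metrics. Consider the energy
\begin{equation}\label{energy}
\E[h]=\int |Dh(x)|^p\,\mathrm dx ,
\end{equation}
where $|Dh|$ is the Hilbert--Schmidt norm of the tangent map and the integral extends over the domain of $h$. A Sobolev mapping is \emph{$p$-harmonic} if it is a weak solution of the Euler--Lagrange system
\begin{equation}\label{system}
\dv\big(|Dh|^{p-2}Dh\big)=0 ,
\end{equation}
the divergence being covariant. We always mean this coupled system, and not a pair of scalar $p$-Laplace equations.

\medskip
\textbf{Harmonic Diffeomorphisms.} Schoen and Yau \cite{SY} and Sampson \cite{Sa} proved that a harmonic map homotopic to a diffeomorphism is itself a diffeomorphism, if the target is negatively curved. Without a curvature hypothesis one has the following.

\begin{theorem}[Jost--Schoen, \cite{JS}]
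Every diffeomorphism $\varphi\colon\sX\to\sY$ is homotopic to a harmonic diffeomorphism, which has the least Dirichlet energy among the diffeomorphisms homotopic to $\varphi$.
\end{theorem}

Behind it are the estimates of Lewy \cite{Le} and Heinz \cite{He}, which keep the Jacobian of a harmonic homeomorphism away from zero.

For $p\neq2$ the system \eqref{system} degenerates where $Dh=0$, and there is no holomorphic Hopf differential to control this set. The closest results concern the Dirichlet problem. Iwaniec, Koski and Onninen \cite{IKoO} found a minimum principle for the Jacobian in the plane and deduced a Rad\'o--Kneser--Choquet theorem. Adamowicz, J\"a\"askel\"ainen and Koski \cite{AJK} extended this to convex targets in surfaces of nonpositive curvature. Both papers need a regular boundary and regular boundary data, because their lower bound for the Jacobian comes from the boundary. On a closed surface there is no such source. To the best of our knowledge, the existence of $p$-harmonic diffeomorphisms has remained open even between two given hyperbolic surfaces.

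\medskip
\textbf{Monotone Mappings.} A minimizing sequence of homeomorphisms may lose injectivity in the limit, which leads to the following class.

\begin{definition}
A continuous surjection between compact metric spaces is \emph{monotone} if all its fibers are connected.
\end{definition}

Iwaniec and Onninen \cite{IO} showed that monotone Sobolev mappings of surfaces are strong limits of homeomorphisms, and that \eqref{energy} attains its minimum among them when $p\ge2$. In nonpositive curvature, monotonicity of unconstrained minimizers can be approached through the theorem of Petrunin and Stadler on saddle maps \cite{PS}. Neither result prevents a minimizer from collapsing an arc, or an open set, to a point.

\medskip
\textbf{The $p$-Harmonic Jost--Schoen Theorem.} Our main result is the following.

\begin{theorem}\label{main}
Let $2<p<\infty$ and let $\varphi\colon\sX\to\sY$ be a diffeomorphism. Then $\E$ attains its minimum among the $\W^{1,p}$-homeomorphisms homotopic to $\varphi$. This is also the minimum among the monotone $\W^{1,p}$-mappings homotopic to $\varphi$. Every minimizer, in either class, is a $p$-harmonic $\mathscr C^\infty$-diffeomorphism.
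\end{theorem}

No assumption is made on the genus or on the curvatures. There is also a version with boundary. By a \emph{Jordan domain} in $\sX$ or $\sY$ we mean what remains after removing finitely many disjoint closed topological disks, possibly none.

\begin{theorem}\label{boundary}
Let $2<p<\infty$, let $\X\subset\sX$ and $\Y\subset\sY$ be homeomorphic Jordan domains, and let $h\colon\overline\X\to\overline\Y$ be a monotone mapping in $\W^{1,p}(\X,\sY)$. Assume one of the following:
\begin{itemize}
\item[(a)] $h$ has the least energy among the monotone $\W^{1,p}$-mappings homotopic to it relative to $\partial\X$;
\item[(b)] $h$ is $p$-harmonic in $h^{-1}(\Y)$.
\end{itemize}
Then $h\colon h^{-1}(\Y)\to\Y$ is a $p$-harmonic $\mathscr C^\infty$-diffeomorphism.
\end{theorem}

Thus an energy-minimal deformation can lose injectivity only over $\partial\Y$. For $p=2$ and planar domains, compare \cite{IKKO,CIKO}.

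\begin{remark}
Theorem \ref{main} fails for every $p<2$, and collapse onto $\partial\Y$ does occur in Theorem \ref{boundary}. Both examples are in Section \ref{after}.
\end{remark}

\begin{remark}
The method is that of \cite{IO}, with roots in \cite{JS}. One pulls back a small convex cell of the target and replaces the mapping, on this \emph{pre-cell}, by a diffeomorphism of no greater energy. Nothing is known about the boundary of a pre-cell, so the replacement must be controlled from within. In \cite{IO,IO2} this is possible because the equations are uncoupled \cite{AS}, but the energy that decreases is then not \eqref{energy}. What is new here is an interior Harnack inequality for the Jacobian of the coupled system, see \eqref{harnack}.
\end{remark}

From now on $2<p<\infty$ is fixed.

\section{Topological Preliminaries}

\subsection*{Monotone Mappings}
We use three known facts about monotone mappings $h\colon\overline\X\to\overline\Y$ between homeomorphic Jordan domains; see \cite{Yo} and \cite[Sections 1 and 2]{IO}.
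\begin{itemize}
\item The preimage of every connected set is connected.
\item A mapping is monotone if and only if it is a uniform limit of homeomorphisms. Hence uniform limits of monotone mappings are monotone, and $h(\partial\X)=\partial\Y$.
\item If $\Q\Subset\Y$ is a simply connected Jordan domain with nonempty boundary, then $h^{-1}(\Q)\Subset\X$ is a simply connected domain.
\end{itemize}

\subsection*{Cells and Pre-cells}
Fix $\delta_0>0$ so small that every geodesic disk in $\sY$ of radius at most $6\delta_0$ is strongly convex, and the squared distance from its center has positive definite Hessian in it. We also require $\delta_0$ to be as small as in Lemma \ref{convexity} below.

\begin{definition}\label{precell}
A \emph{cell} is an open geodesic disk $\Q\subset\sY$ of radius $\delta\le\delta_0$. A domain $\U\subset\sX$ is a \emph{pre-cell} of $\Q$ for a continuous map $h\colon\overline\U\to\overline\Q$ if
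\begin{itemize}
\item $\U$ is homeomorphic to the plane, $h(\U)=\Q$ and $h(\partial\U)\subset\partial\Q$;
\item the preimage of every connected subset of $\Q$ is connected.
\end{itemize}
\end{definition}

By compactness, $h(\partial\U)=\partial\Q$. The three facts above show that $h^{-1}(\Q)$ is a pre-cell whenever $h$ is monotone and $\Q\Subset\Y$.

The next lemma supplies substitutes for the linear functions on a convex planar domain.

\begin{lemma}\label{cells}
For every cell $\Q$ there is a family $\cL$ of smooth functions, defined near $\overline\Q$, such that the following hold.
\begin{itemize}
\item[(i)] Each $\ell\in\cL$ belongs to a coordinate system $(\rho,\ell)$ in which the metric is $\mathrm d\rho^2+G^2\mathrm d\ell^2$. On $\overline\Q$, the quantities $\ell$, $\log G$ and $|\mathrm d\log G|$ are bounded uniformly in $\ell$.
\item[(ii)] Every line in the tangent plane at a point $y\in\overline\Q$ is the kernel of $\mathrm d\ell(y)$ for some $\ell\in\cL$.
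\item[(iii)] There are compact sets $K_t$ exhausting $\Q$ such that $\{\ell>c\}\cap(\Q\setminus K_t)$ and $\{\ell<c\}\cap(\Q\setminus K_t)$ are connected for all $\ell\in\cL$ and $c\in\R$.
\item[(iv)] A neighborhood of $\overline\Q$ retracts onto $\overline\Q$ by a map that does not increase lengths.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y_0$ be the center of $\Q$. For each point $\eta$ at distance $2\delta$ from $y_0$, take geodesic polar coordinates $(\rho,\ell)$ about $\eta$. By convexity, $\overline\Q$ is seen from $\eta$ within an angle less than $\pi$. So $\ell$ has a smooth branch near $\overline\Q$, and (i) holds. Every geodesic through $y\in\overline\Q$ reaches one of the points $\eta$, which gives (ii).

Let $K_t$, $t<\delta$, be the concentric closed disks. A level curve of $\ell$ is a geodesic, so it meets each circle $\partial K_t$ at most twice. Hence $\{\ell>c\}\cap\partial K_t$ is connected. The radii for which this set is nonempty form an interval, since $\ell$ has no critical points. As $\{\ell>c\}$ is open, the arcs on nearby circles are joined by radial segments. The same applies to $\{\ell<c\}$, proving (iii). For (iv), use the radial retraction.
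\end{proof}

\section{Analytical Requisites}

\subsection{Sobolev Mappings Between Surfaces}
Embed $\sY$ smoothly and isometrically in some $\R^n$. Let $\U$ be a pre-cell. Since $p>2$, the space $\W^{1,p}_\circ(\U)$ consists of the functions in $\W^{1,p}(\U)$ that are continuous on $\overline\U$ and vanish on $\partial\U$. Extended by zero, they belong to $\W^{1,p}(\sX)$. Bounded sets in $\W^{1,p}_\circ(\U)$ are therefore precompact in $\mathscr C(\overline\U)$, however irregular $\partial\U$ may be.

For a $p$-harmonic map $u\in\W^{1,p}(\U,\sY)$, the system \eqref{system} takes the form
\begin{equation}\label{weak}
\int_\U|Du|^{p-2}\langle Du,D\phi\rangle=\int_\U\langle\mathbf n,\phi\rangle,\qquad \phi\in\W^{1,p}_\circ(\U,\R^n).
\end{equation}
Here $\mathbf n(x)$ is normal to $\sY$ at $u(x)$, and $|\mathbf n|\le C|Du|^p$.

\subsection{Mappings with Small Range}
The following is a form of the uniqueness theorem of Fardoun and Regbaoui \cite{FR}.

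\begin{lemma}\label{convexity}
Let $\delta_0=\delta_0(p,\sY)$ be small enough. Let $u\in\W^{1,p}(\U,\sY)$ be $p$-harmonic, with values within distance $\delta_0$ of a point $y_0\in\sY$. If $v\in\W^{1,p}(\U,\sY)$, $v-u\in\W^{1,p}_\circ(\U,\R^n)$ and $v\ne u$, then $\E[v]>\E[u]$.
\end{lemma}

\begin{proof}
Put $\psi=v-u$. Testing \eqref{weak} with $|\psi|^2(u-y_0)$ gives
\[
\int|Du|^p|\psi|^2\le C\delta_0\int|Du|^p|\psi|^2+2\delta_0\int|Du|^{p-1}|\psi||D\psi| .
\]
For small $\delta_0$ it follows that
\begin{equation}\label{hardy}
\int|Du|^p|\psi|^2\le C\delta_0^2\int|Du|^{p-2}|D\psi|^2 .
\end{equation}
By convexity of the integrand and \eqref{weak},
\[
\E[v]-\E[u]\ge p\int\langle\mathbf n,\psi\rangle+c\int|Du|^{p-2}|D\psi|^2+c\int|D\psi|^p .
\]
Both $u$ and $v$ take values in $\sY$, so the component of $\psi$ normal to $\sY$ at $u$ is $O(|\psi|^2)$. Thus $|\langle\mathbf n,\psi\rangle|\le C|Du|^p|\psi|^2$. By \eqref{hardy}, the second term absorbs the first when $\delta_0$ is small.
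\end{proof}

\subsection{Equations in the Plane}
We shall cite the following results, besides Schauder theory and the basic theory of quasiconformal mappings \cite{AIM}.

\smallskip
\emph{Uhlenbeck's estimate} \cite{Uh,GM}. If $v\in\W^{1,p}(B_s,\R^2)$ minimizes $\int(\eps^2+|\nabla v|^2)^{p/2}$ with its own boundary values on a disk $B_s$, then
\begin{equation}\label{uhl}
\sup_{B_{s/2}}|\nabla v|+s^{\vartheta_0}[\nabla v]_{\mathscr C^{\vartheta_0}(B_{s/2})}\le C\Big(\fint_{B_s}(\eps^2+|\nabla v|^2)^{p/2}\Big)^{1/p}.
\end{equation}
The constants $C$ and $\vartheta_0>0$ depend only on $p$; by scaling they do not depend on $\eps>0$.

\smallskip
\emph{The Hartman--Wintner theorem} \cite{HW}. Let $w$ be a nonconstant solution of $\Delta w+b\cdot\nabla w=0$ in a planar domain, with $b$ smooth. Near a critical point, the level set of $w$ consists of at least four arcs issuing from that point. They separate sectors in which $w$ is alternately above and below the critical value.

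\smallskip
\emph{The complex gradient} \cite{BI}. If $\omega$ is a scalar $p$-harmonic function in a planar domain, then $\omega_z$ is quasiregular, with distortion bounded in terms of $p$.

\section{Replacement inside a given pre-cell}

\begin{proposition}\label{replacement}
Let $\U$ be a pre-cell of $\Q$ for a mapping $h\in\mathscr C(\overline\U)\cap\W^{1,p}(\U,\sY)$. Then there is a $p$-harmonic $\mathscr C^\infty$-diffeomorphism $h_\U$ of $\U$ onto $\Q$ such that $h_\U-h\in\W^{1,p}_\circ(\U,\R^n)$.
\end{proposition}

\begin{proof}
We construct diffeomorphisms solving nondegenerate systems in Steps 1--3. Steps 4--8 show that their Jacobians cannot degenerate, and Step 9 passes to the limit.

\medskip
\textbf{\textit{Step 1}}. \textit{The regularized problem}.
For $0<\eps\le1$, let $u=u_\eps$ minimize
\[
\int_\U H^p,\qquad H=\big(\eps^2+|Du|^2\big)^{1/2},
\]
among the maps $u\colon\U\to\overline\Q$ with $u-h\in\W^{1,p}_\circ(\U,\R^n)$. The direct method provides a minimizer, with energy bounded independently of $\eps$. By Lemma \ref{cells}(iv), $u$ also minimizes among maps with values in a fixed neighborhood of $\overline\Q$. Hence
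\begin{equation}\label{reg}
\dv(\lambda Du)=0,\qquad\lambda=H^{p-2}.
\end{equation}

All our estimates are local. Fix an isothermal coordinate $z=x+iy$ that maps a relatively compact part of $\U$ onto the unit disk, and use isothermal coordinates near $\overline\Q$ as well. The symbols $\nabla$ and $\Delta$ refer to the coordinate $z$. A disk $B=B(a,r)$ is called \emph{small} if $|a|\le1/2$ and $r\le r_0$; the concentric disk of radius $kr$ is $kB$. The radius $r_0$ will be decreased finitely many times. \emph{Neither $r_0$ nor the constants $c,C$ depend on $\eps$ or on the disk.}

We claim that for some $\vartheta>0$ and all small disks,
\begin{equation}\label{C1}
\sup_BH+r^\vartheta[\nabla u]_{\mathscr C^\vartheta(B)}\le C\Big(\fint_{2B}H^p\Big)^{1/p}.
\end{equation}
This is the usual freezing argument \cite{GM}, which we recall to exhibit the uniformity. The integrand is $\sigma(z)\big(\eps^2+k(z,u)|\nabla u|^2\big)^{p/2}$, with $\sigma$ and $k$ smooth and positive. By Morrey's embedding, $u$ is uniformly H\"older continuous with exponent $\gamma=1-2/p$.

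On a disk $B_s\subset2B$, let $v$ minimize the functional with $\sigma$ and $k$ frozen at the center, with the boundary values of $u$. Its values lie in the convex hull of $u(\partial B_s)$, so it competes with $u$. Along both maps the true and frozen integrands have ratio $1+O(s^\gamma)$. Writing $I(s)=\fint_{B_s}H^p$, uniform convexity gives $\fint_{B_s}|\nabla u-\nabla v|^p\le Cs^\gamma I(s)$. By \eqref{uhl}, for concentric disks with $t\le s/2$,
\begin{align*}
I(t)&\le C\big(1+(s/t)^2s^\gamma\big)I(s),\\
\fint_{B_t}|\nabla u-(\nabla u)_{B_t}|^p&\le C\big((t/s)^{p\vartheta_0}+(s/t)^2s^\gamma\big)I(s).
\end{align*}
Iterating the first inequality gives $I(s)\le C_\tau(r/s)^\tau I(r)$ for any $\tau>0$ and $s\le r\le r_0(\tau)$. In the second, take $t/r=\frac12(s/r)^{1+\gamma/4}$ and $\tau$ small. Its right side is then at most $C(t/r)^{p\vartheta}I(r)$, and Campanato's theorem yields \eqref{C1}.

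In particular, $H\le C$ on small disks. Since \eqref{reg} is nondegenerate, $u$ is $\mathscr C^\infty$-smooth in $\U$.

\medskip
\textbf{\textit{Step 2}}. \textit{Kneser's argument}.
Let $\ell\in\cL$ and $w=\ell\circ u$. In the coordinates $(\rho,\ell)$, the equation in \eqref{reg} for the second variable is
\begin{equation}\label{scalar}
\dv(\mu\nabla w)=f\mu|\nabla w|^2,\qquad \mu=\lambda\,G(u)^2,\quad f=(\partial_\ell\log G)(u).
\end{equation}
It holds in every isothermal coordinate on $\U$, and $|f|\le C$. It has the form $\Delta w+b\cdot\nabla w=0$ with smooth $b$. Also $w$ is nonconstant, because $u(\partial\U)=\partial\Q$.

We claim that \emph{the sets $\{w>c\}$ and $\{w<c\}$ in $\U$ are connected}. Let $V_1$ and $V_2$ be components of the first. By the strong maximum principle, the maximum of $w$ on $\overline{V_i}$ is attained at a point $x_i\in\partial\U$. Choose $c'$ with $c<c'<\min_iw(x_i)$, and put
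\[
S_t=h^{-1}\big(\{\ell>c'\}\cap(\Q\setminus K_t)\big).
\]
This set is connected, by Lemma \ref{cells}(iii) and Definition \ref{precell}. As $K_t$ exhausts $\Q$, the sets $S_t$ approach $\partial\U$, where $u=h$. Thus $w>c$ on $S_t$ once $K_t$ is large. On the other hand, $S_t$ contains all points of $\U$ close to $x_1$ or $x_2$. So it meets both $V_1$ and $V_2$, and $V_1=V_2$. The set $\{w<c\}$ is treated in the same way.

Suppose $w$ has a critical point, with value $c$. Join two of the Hartman--Wintner sectors where $w>c$ by an arc in $\{w>c\}$, and close the arc through the critical point. This Jordan curve separates two sectors where $w<c$, contradicting the claim. Therefore $\nabla w\ne0$ in $\U$.

Every component of a level set of $w$ is now a properly embedded line in $\U$; closed curves are excluded by the maximum principle. Two such lines would cut $\U$ into three parts, again contradicting the claim. So \emph{every level set of $w$ is connected}.

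By Lemma \ref{cells}(ii), $Du$ is invertible everywhere. Thus $u$ is open, $u(\U)\subset\Q$, and $u\colon\U\to\Q$ is a proper local diffeomorphism. As $\Q$ is simply connected, $u$ is a diffeomorphism onto $\Q$.

\medskip
\textbf{\textit{Step 3}}. \textit{Stream functions}.
For linear equations in divergence form, the conjugate function is a standard tool \cite{AN}. Equation \eqref{scalar} acquires that form through an integrating factor. For $x\in\U$, let $\Gamma_x$ be the part of the maximal gradient line of $w$ in $\U$ that precedes $x$, and set
\[
m(x)=\exp\Big(-\int_{\Gamma_x}f\,\mathrm dw\Big).
\]
Along $\Gamma_x$ the function $w$ increases within a bounded range. So $m$ is a Borel function with $c\le m\le C$.

In a small flow box of $\nabla w$, the function $m$ is the product of a smooth positive solution $m_0$ of $\nabla m_0\cdot\nabla w=-fm_0|\nabla w|^2$ and a function constant on gradient lines. By \eqref{scalar}, $m_0\mu*\mathrm dw=\mathrm d\xi$, where $(w,\xi)$ are coordinates in the box and $\xi$ is constant on gradient lines. Hence $m\mu*\mathrm dw=k(\xi)\,\mathrm d\xi$, with $k$ bounded above and below by positive constants. This form is closed in the sense of distributions.

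Since $\U$ is simply connected, there is a locally Lipschitz function $w^*$ on $\U$ with $\mathrm dw^*=m\mu*\mathrm dw$. It is strictly monotone along the level curves of $w$, which are connected. We conclude that
\begin{equation}\label{stream}
\begin{gathered}
(w,w^*)\colon\U\to\R^2\ \text{ is injective and locally bi-Lipschitz},\\
\nabla w^*\perp\nabla w,\qquad c\lambda|\nabla w|\le|\nabla w^*|\le C\lambda|\nabla w|\quad\text{a.e.}
\end{gathered}
\end{equation}
The constants in the last line are independent of $\eps$ and $\ell$.

\medskip
\textbf{\textit{Step 4}}. \textit{The gradient is doubling}.
We prove that on small disks
\begin{equation}\label{doubling}
\sup_{2B}H\le C\sup_BH .
\end{equation}
Write $t=|Du|$ and $\A(s)=(\eps^2+s^2)^{(p-2)/2}s$, so that $\lambda t=\A(t)$. Then
\begin{equation}\label{growth}
k\A(s)\le\A(ks)\le k^{p-1}\A(s)\quad\text{for }k\ge1,\qquad s\A'(s)\ge\A(s).
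\end{equation}
By compactness, there are finitely many $\ell_j\in\cL$ such that the functions $w_j=\ell_j\circ u$ satisfy $\sum_j|\nabla w_j|^2\ge ct^2$. Let $B=B(a,r)$, and subtract constants so that $w_j$ and $w_j^*$ vanish at $a$. Define
\[
P=\max_j\,\max\Big\{\frac{|w_j|}r,\ \A^{-1}\Big(\frac{|w_j^*|}r\Big)\Big\}.
\]
The map $(w_j,w_j^*)$ is injective and takes $\{P\le s\}$ into a rectangle of area $4r^2s\A(s)$. By \eqref{stream}, the Jacobians of these maps add up to at least $c\,t\A(t)$. The area formula gives
\begin{equation}\label{area}
\int_{5B\cap\{P\le s\}}t\A(t)\le Cr^2s\A(s),\qquad s>0 .
\end{equation}

Put $F=t\A(t)/(P\A(P))$. From \eqref{stream} and \eqref{growth}, almost everywhere on $\{P>0\}$,
\begin{equation}\label{logP}
r|\nabla\log P|\le C\max\Big\{\frac tP,\frac{\A(t)}{\A(P)}\Big\}\le C\big(1+F^{1-1/p}\big).
\end{equation}
Indeed, the maximum is at most $1$ where $t\le P$. Where $t\ge P$ we have $t/P\le\A(t)/\A(P)\le(t/P)^{p-1}$, so that $(\A(t)/\A(P))^{p/(p-1)}\le F$.

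Let $s_0=\sup_BP>0$, $s_1=\sup_{4B}P$ and $L=\log(s_1/s_0)$. Consider
\[
\Lambda=\min\big\{L,\ \log^+(P/s_0)\big\},
\]
which vanishes on $B$. The maps $(w_j,w_j^*)$ are open, so $P$ obeys the maximum principle. Thus $\Lambda$ takes the value $L$ on every circle $|z-a|=R$ with $4r<R<5r$. On such a circle,
\[
L\le\fint_{|z-a|=R}\Lambda+\int_{|z-a|=R}|\nabla\Lambda| .
\]
Average over $R$ and apply the Poincar\'e inequality, using $\Lambda=0$ on $B$. By \eqref{logP} and H\"older's inequality,
\[
L\le Cr\fint_{5B}|\nabla\Lambda|\le C+C\Big(\frac1{r^2}\int_{5B\cap\{s_0<P<s_1\}}F\Big)^{1-1/p}.
\]
The last set of integration is covered by at most $2L+1$ sets of the form $\{s<P\le2s\}$. By \eqref{area} and \eqref{growth}, each contributes at most $Cr^2$. Hence $L\le C+C(2L+1)^{1-1/p}$, which forces $L\le C$.

So $s_1\le Cs_0$, while $s_0\le C\sup_Bt$ by \eqref{stream} and \eqref{growth}. Using \eqref{area} with $s=s_1$,
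\[
\fint_{4B}H^p\le C\eps^p+C\fint_{4B}t\A(t)\le C\eps^p+Cs_1\A(s_1)\le C\sup_BH^p .
\]
Now \eqref{doubling} follows from \eqref{C1}.

\medskip
\textbf{\textit{Step 5}}. \textit{A differential inequality for the Jacobian}.
Define the positive function
\[
T=\lambda\,|u_x\wedge u_y| ,
\]
where the area is measured in the metric of $\sY$. There is $N=N(p)>0$ such that, on small disks,
\begin{equation}\label{subharmonic}
\Delta T^{-N}\ge-C\,T^{-N}.
\end{equation}
Inequalities of this kind are due to \cite{IKoO,AJK}. We give a derivation that allows any curvature.

Let $\bD$ be the pulled-back connection, and extend the metric $\langle\cdot,\cdot\rangle$ of $\sY$ complex bilinearly. Put $\ba=\sqrt\lambda\,u_z$ and $\kappa=\lambda_z/(2\lambda)$. Since $\bD_{\bar z}u_z=\bD_zu_{\bar z}$, equation \eqref{reg} says that
\[
\bD_{\bar z}\ba=-\kappa\,\bar\ba .
\]
As $Du$ is invertible, $\ba$ and $\bar\ba$ form a basis. Write $\bD_z\ba=\alpha\,\ba+\beta\,\bar\ba$. The function $T$ is a constant multiple of the area form evaluated on $(\ba,\bar\ba)$, so $(\log T)_z=\alpha$. If $K$ is the Gauss curvature of $\sY$, then
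\[
\bD_{\bar z}\bD_z\ba-\bD_z\bD_{\bar z}\ba=K\big(\langle u_z,\ba\rangle u_{\bar z}-\langle u_{\bar z},\ba\rangle u_z\big).
\]
Comparing the coefficients of $\ba$, we obtain
\begin{equation}\label{bochner}
(\log T)_{z\bar z}=|\kappa|^2-|\beta|^2-K\langle u_z,u_{\bar z}\rangle .
\end{equation}
The last term is bounded, by Step 1.

To estimate $\kappa$, differentiate $\langle\ba,\bar\ba\rangle$ and use $|\langle\ba,\ba\rangle|\le\langle\ba,\bar\ba\rangle$. This gives
\[
\big|\partial_z\log\langle\ba,\bar\ba\rangle\big|\le|\alpha|+|\beta|+|\kappa| .
\]
Up to a fixed smooth positive factor, $\langle\ba,\bar\ba\rangle$ equals $\lambda|Du|^2$. The definition of $\lambda$ implies $|\nabla\log\lambda|\le\frac{p-2}p|\nabla\log(\lambda|Du|^2)|$. Therefore $|\kappa|\le\frac{p-2}{2p}(|\alpha|+|\beta|+|\kappa|+C)$, that is,
\[
|\kappa|\le k\,(|\alpha|+|\beta|+C),\qquad k=\frac{p-2}{p+2}<1 .
\]
Maximizing over $|\beta|$ gives $|\kappa|^2-|\beta|^2\le\frac{k^2}{1-k^2}(|\alpha|+C)^2$. With $N=2k^2/(1-k^2)$, identity \eqref{bochner} yields $(\log T)_{z\bar z}\le N|(\log T)_z|^2+C$. This is \eqref{subharmonic}.

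\medskip
\textbf{\textit{Step 6}}. \textit{Disks on which the system does not degenerate}.
For every $M\ge1$ there is a constant $C_M$ such that, on small disks,
\begin{equation}\label{good}
\sup_{4B}H\le M\inf_{4B}H\qquad\Longrightarrow\qquad\sup_{2B}T\le C_M\inf_{2B}T .
\end{equation}
In this step the constants may depend on $M$.

Rescale $B$ to the unit disk, and divide $u-u(a)$ by $r\sup_{4B}H$. By \eqref{C1} and \eqref{doubling}, the system \eqref{reg} becomes a uniformly elliptic system in nondivergence form, whose coefficients and right side have bounded H\"older norms. The Schauder estimates give $|\nabla\log\lambda|\le C/r$ on $3B$.

Let $\ell\in\cL$ and $w=\ell\circ u$. By \eqref{scalar}, $|w_{z\bar z}|\le Cr^{-1}|w_z|$ on $3B$, and $w_z\neq0$. Taking the Cauchy transform of $w_{z\bar z}/w_z$, we write $w_z=e^s\Phi$ on $3B$, where $|s|\le C$ and $\Phi$ is holomorphic without zeros.

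By \eqref{stream}, $g=w+iw^*/\lambda(a)$ is a quasiconformal homeomorphism on $3B$ with bounded distortion. Both $|\nabla g|^2$ and its Jacobian are comparable to $|\Phi|^2$. The local quasisymmetry of $g$ implies
\[
\int_{\frac52B}|\Phi|^2\le C\big(\diam g(\tfrac52B)\big)^2\le C\big(\diam g(B)\big)^2\le Cr^2\sup_B|\Phi|^2 .
\]
Hence $|\Phi|\le C_1\sup_B|\Phi|$ on $\frac94B$. The nonnegative harmonic function $\log\big(C_1\sup_B|\Phi|/|\Phi|\big)$ equals $\log C_1$ somewhere in $\overline B$. By Harnack's inequality it is bounded on $2B$. Thus $\sup_{2B}|\nabla w|\le C\inf_{2B}|\nabla w|$, uniformly in $\ell$.

By Lemma \ref{cells}(i) and (ii), the two singular values of $Du$ at any point are comparable to the supremum and the infimum of $|\nabla(\ell\circ u)|$ over $\ell\in\cL$. So each of them varies by a bounded factor on $2B$, and so does $\lambda$. This proves \eqref{good}.

\medskip
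\textbf{\textit{Step 7}}. \textit{The Jacobian is large on a definite part of every disk}.
We claim that there is $c_0\in(0,1)$ such that, after decreasing $r_0$,
\begin{equation}\label{subdisk}
\begin{gathered}
\text{every small disk $B(a,r)$ contains a disk of radius $c_0r$}\\
\text{on which }\ T\ge c_0\sup_{B(a,2r)}T .
\end{gathered}
\end{equation}
Otherwise there are maps $u_j=u_{\eps_j}$ and disks $B_j=B(a_j,r_j)$, with $r_j\to0$, for which \eqref{subdisk} fails with $c_0=1/j$. Let $M_j=\sup_{B_j}H_j$. By \eqref{good} and \eqref{doubling}, necessarily
\begin{equation}\label{degenerate}
M_j^{-1}\inf_{4B_j}H_j\to0 .
\end{equation}
In particular, $\eps_j/M_j\to0$. In the isothermal coordinates of the target, set
\[
v_j(z)=\frac{u_j(a_j+r_jz)-u_j(a_j)}{r_jM_j}.
\]
By \eqref{doubling} and \eqref{C1}, a subsequence converges in $\mathscr C^1_{\rm loc}(\C)$ to a map $v\colon\C\to\R^2$. Since $r_j\to0$ and $r_jM_j\to0$, both metrics become flat in the limit, and
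\[
\dv\big(|\nabla v|^{p-2}\nabla v\big)=0\quad\text{in }\C .
\]
The gradient $\nabla v$ does not vanish identically in the unit disk. By \eqref{degenerate}, it vanishes somewhere in $\C$.

The rescaled functions $T_j/M_j^p$ converge locally uniformly to a positive multiple of $|\nabla v|^{p-2}|\det\nabla v|$. Because \eqref{subdisk} fails, $\det\nabla v\equiv0$ in the unit disk.

Let $V$ be a component of $\{\nabla v\ne0\}$ that meets the unit disk. The map $v$ is smooth in $V$ and has rank one on an open subset. There, locally, $v=\gamma\circ\omega$, with $\gamma$ a unit speed curve and $\nabla\omega\ne0$. The equation becomes
\[
\gamma'(\omega)\dv\big(|\nabla\omega|^{p-2}\nabla\omega\big)+\gamma''(\omega)|\nabla\omega|^p=0 ,
\]
so $\gamma''=0$. After a rotation of the target, the coordinate $v^2$ is constant on an open subset of $V$. It solves a linear elliptic equation with smooth coefficients in $V$, so it is constant on all of $V$. Consequently, $v^1$ is a scalar $p$-harmonic function in $V$.

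Put $\Psi=v^1_z$ in $V$ and $\Psi=0$ elsewhere. This function is continuous in $\C$, and it is quasiregular and zero-free in $V$. Let $\chi$ be a quasiconformal homeomorphism of $\C$ whose Beltrami coefficient agrees in $V$ with that of $\Psi$. Then $\Psi\circ\chi^{-1}$ is continuous, and holomorphic off its zero set. By Rad\'o's theorem it is entire.

Thus $\C\setminus V$ is discrete and nonempty, and $\Psi=v^1_z$ everywhere. The function $\Psi$ has positive winding number on a small circle about one of its zeros. But $\Psi$ is a locally uniform limit of the functions $(v^1_j)_z$, which have no zeros by Step 2. This contradiction proves \eqref{subdisk}.

\medskip
\textbf{\textit{Step 8}}. \textit{The Harnack inequality}.
We show that for some $R>0$, independent of $\eps$,
\begin{equation}\label{harnack}
\sup_{B(0,R)}T\le C\inf_{B(0,R)}T .
\end{equation}
The argument is in the spirit of Domar \cite{Do}. Take $R\le r_0/4$, and divide $T$ by a constant so that $\sup_{B(0,R)}T=1$. This affects neither \eqref{subharmonic} nor \eqref{subdisk}.

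By \eqref{subdisk}, $\sup_{2B}T\le c_0^{-1}\sup_BT$. Iterating, we find $q>0$ such that $\sup_{B(a,r)}T\ge c(r/R)^q$ whenever $|a|<2R$ and $r\le R$. By \eqref{subdisk} again, the function $W=T^{-N}$ is at most $C(R/r)^{qN}$ on a subset of $B(a,r)$ of relative area $c_0^2$. The mean value inequality for \eqref{subharmonic} now gives
\begin{align*}
W(a)&\le\fint_{B(a,r)}W+Cr^2\sup_{B(a,r)}W\\
&\le\big(1-\tfrac12c_0^2\big)\sup_{B(a,r)}W+C(R/r)^{qN},
\end{align*}
provided $R$ is small enough.

Let $d(a)=2R-|a|$, and choose $a\in B(0,2R)$ that maximizes $d^{\,qN}W$. Take $r=\tau d(a)$, where $\tau\in(0,\frac12)$ is fixed so that
\[
\big(1-\tfrac12c_0^2\big)(1-\tau)^{-qN}\le1-\tfrac14c_0^2 .
\]
By the choice of $a$, we have $\sup_{B(a,r)}W\le(1-\tau)^{-qN}W(a)$. Hence $d(a)^{qN}W(a)\le CR^{qN}$. It follows that $W\le C$ on $B(0,R)$, which is \eqref{harnack}.

\medskip
\textbf{\textit{Step 9}}. \textit{Removing the regularization}.
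Along a sequence $\eps\to0$, the maps $u_\eps$ converge weakly in $\W^{1,p}(\U)$, uniformly on $\overline\U$ and, by \eqref{C1}, in $\mathscr C^1_{\rm loc}(\U)$. The limit $h_\U$ is $p$-harmonic, and $h_\U-h\in\W^{1,p}_\circ(\U,\R^n)$.

Let $J$ be its Jacobian determinant. Every point of $\U$ is the center of a chart as in Step 1, and \eqref{harnack} passes to the limit. So the zero set of $|Dh_\U|^{p-2}|J|$, which is the zero set of $J$, is both open and closed in $\U$.

Each $u_\eps$ maps $\U$ onto $\Q$, and $h_\U(\partial\U)=\partial\Q$. By uniform convergence, $h_\U(\U)\supset\Q$. The area formula then excludes $J\equiv0$. Therefore $J$ vanishes nowhere.

As in Step 2, $h_\U$ is a proper local diffeomorphism of $\U$ onto $\Q$, and hence a diffeomorphism. Since $Dh_\U\ne0$, the system \eqref{system} is nondegenerate along $h_\U$, so $h_\U$ is $\mathscr C^\infty$-smooth.
\end{proof}

\section{Completing the proofs of Theorems \ref{main} and \ref{boundary}}

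\begin{proof}[Proof of Theorem \ref{boundary}]
Let $\Q\Subset\Y$ be a cell and $\U=h^{-1}(\Q)\Subset\X$ its pre-cell. Take $h_\U$ from Proposition \ref{replacement}. We show that $h=h_\U$ in $\U$.

In case (a), define
\[
\widetilde h=\begin{cases}h_\U&\text{in }\U,\\ h&\text{in }\overline\X\setminus\U.\end{cases}
\]
This map is continuous and belongs to $\W^{1,p}(\X,\sY)$. Its fibers over $\Q$ are points, and its other fibers are those of $h$. So it is monotone. Geodesics in $\overline\Q$ provide a homotopy from $h$ to $\widetilde h$ that is fixed outside $\U$. If $h\ne h_\U$ in $\U$, Lemma \ref{convexity} gives $\E[\widetilde h]<\E[h]$, contrary to (a).

In case (b), both $h$ and $h_\U$ satisfy the hypotheses of Lemma \ref{convexity} in $\U$. If they were different, each would have smaller energy than the other.

Thus $h\colon h^{-1}(\Q)\to\Q$ is a smooth $p$-harmonic diffeomorphism for every cell $\Q\Subset\Y$. These cells cover $\Y$, and the theorem follows.
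\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a minimizing sequence among the monotone $\W^{1,p}$-mappings homotopic to $\varphi$. As $p>2$, a subsequence converges uniformly and weakly in $\W^{1,p}$. The limit is monotone and homotopic to $\varphi$. By lower semicontinuity it is a minimizer.

Theorem \ref{boundary}(a), with $\X=\sX$ and $\Y=\sY$, shows that every minimizer in this class is a $p$-harmonic $\mathscr C^\infty$-diffeomorphism. Since homeomorphisms are monotone, the two minima coincide and have the same minimizers.
\end{proof}

\section{Applications to Three Univalence Theorems}

\subsection{The theorem of Schoen--Yau and Sampson}
In nonpositive curvature, no a priori constraint of injectivity or monotonicity is needed.

\begin{theorem}
Let $\sY$ have nonpositive curvature and let $2<p<\infty$. Every $p$-harmonic map $g\in\W^{1,p}(\sX,\sY)$ homotopic to a diffeomorphism is a $\mathscr C^\infty$-diffeomorphism.
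\end{theorem}

\begin{proof}
Let $h$ be a diffeomorphism from Theorem \ref{main} in the homotopy class of $g$. We use the familiar convexity argument; compare \cite{We}. There is a geodesic homotopy $h_t=\exp_h(t\xi)$ from $h$ to $g$, where $\xi$ is a vector field along $h$ of class $\W^{1,p}$. At almost every point, the Jacobi equation gives
\[
\partial_t^2|Dh_t|^p\ge p\,|Dh_t|^{p-2}\,|\bD\partial_th_t|^2 .
\]
So $\E[h_t]$ is convex in $t$. Its derivative vanishes at $t=0$ and $t=1$, hence it is constant.

It follows that $|Dh_t|^p$ is affine in $t$ at almost every point. Taking $t=0$ above, and using $Dh\neq0$, we get $\bD\xi=0$. Thus $\xi\circ h^{-1}$ is a parallel vector field on $\sY$. Its flow at time one is an isometry $\iota$, and $g=\iota\circ h$.
\end{proof}

\subsection{The theorem of Lewy}

\begin{theorem}
Let $2<p<\infty$. Every $p$-harmonic homeomorphism of class $\W^{1,p}_{\rm loc}$ between open subsets of smooth Riemannian surfaces is $\mathscr C^\infty$-smooth, and its Jacobian vanishes nowhere.
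\end{theorem}

\begin{proof}
The statement is local, so we may regard the two open sets as parts of closed surfaces. Apply Theorem \ref{boundary}(b) to a small closed disk in the domain and its image.
\end{proof}

\subsection{The theorem of Rad\'o--Kneser--Choquet}
In the Euclidean plane the cell need not be small or round. For $p>2$, the next result removes the boundary regularity required in \cite{IKoO}.

\begin{theorem}
Let $2<p<\infty$, let $\U\subset\R^2$ be a bounded simply connected domain, and let $\Q\subset\R^2$ be a bounded convex domain. Suppose that $h\in\mathscr C(\overline\U,\R^2)\cap\W^{1,p}(\U,\R^2)$ maps $\U$ homeomorphically onto $\Q$. Then the minimizer of $\E$ in $h+\W^{1,p}_\circ(\U,\R^2)$ is a $\mathscr C^\infty$-diffeomorphism of $\U$ onto $\Q$.
\end{theorem}

\begin{proof}
The conditions of Definition \ref{precell} on $\U$ and $h$ are satisfied. The proof of Proposition \ref{replacement} uses $\Q$ only through its simple connectivity and Lemma \ref{cells}. That lemma holds here, with $\cL$ the linear functions of norm one, $G=1$, $K_t$ the images of $\overline\Q$ under contractions toward an interior point, and the nearest point retraction. So $h_\U$ exists. By strict convexity of the energy, it is the unique minimizer.
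\end{proof}

\section{Afterword}\label{after}

Two examples show that the main statements cannot be improved in the obvious directions.

\smallskip
\textbf{Exponents below two.} On the round sphere, the dilations $z\mapsto kz$ all have the same Dirichlet energy. As $k\to\infty$, their differentials tend to zero except at one point. Hence their $p$-harmonic energies tend to zero for every $p<2$. No homeomorphism has zero energy, so the infimum is not attained. With the theorem of Jost and Schoen, this shows that an energy-minimal diffeomorphism exists for all pairs of surfaces and all isotopy classes exactly when $p\ge2$.

\smallskip
\textbf{Collapse onto the boundary.} Let $\X=\{1<|z|<2\}$ and $\Y=\{1<|w|<R\}$. Prescribe the values $z/|z|$ on the inner circle and $Rz/|z|$ on the outer one. Let $g_R\colon\X\to\R^2$ be the unconstrained minimizer of $\E$ with these boundary values. As $R\to1$, it converges uniformly to $g_1$, and $|g_1|\le1$ by the maximum principle.

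We cannot have $|g_1|\equiv1$: testing the system with $\phi\,g_1$, for $\phi\in\mathscr C^\infty_\circ(\X)$, would give $Dg_1\equiv0$. So for $R$ close to $1$, the map $g_R$ takes values inside the hole of $\Y$.

Now let $h\colon\overline\X\to\overline\Y$ have the least energy among monotone maps with the same boundary values. If $h^{-1}(\Y)=\X$, Theorem \ref{boundary} would make $h$ $p$-harmonic in $\X$, and hence equal to $g_R$. This is impossible, so $h$ sends some interior points to $\partial\Y$.

\smallskip
One question remains. For $p=2$, Coron and H\'elein \cite{CH} proved that harmonic diffeomorphisms of closed surfaces minimize the energy among all homotopic maps. For $p>2$ we have not determined whether the diffeomorphisms of Theorem \ref{main} have this property when the curvature of $\sY$ is somewhere positive.

\end{document}
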